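\documentclass{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,booktabs,enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\setlist[enumerate]{label=\textup{(\roman*)}}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Pone}{\mathbb{P}^1}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\SU}{\operatorname{SU}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\disc}{\operatorname{disc}}
\newcommand{\Tr}{\operatorname{Tr}}

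\title[Classical groups as Galois groups over $\Q$]{Classical groups of polylogarithmic dimension as Galois groups over $\Q$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 12F12; Secondary 14D05, 20G40, 11R45}
\keywords{inverse Galois problem, classical group, regular realization, quadratic twist, Gaussian period}

\begin{document}

\begin{abstract}
We prove that for odd $q$ the groups $\SL_n(q)$, $\SU_n(q)$, $\Sp_n(q)$ and $\Omega_n^{\epsilon}(q)$ are Galois groups of regular extensions of $\Q(t)$ as soon as $n$ exceeds a fixed power of two auxiliary primes attached to $q$. A power of $\log q$ suffices for almost all primes $q$, and for all odd prime powers under the generalized Riemann hypothesis. In a fixed large dimension $n$, all these groups are realized for all primes $q$ outside a set of density at most $\exp(-n^{1/11})$. Hence the proportion of simple groups of Lie type which are Galois groups over $\Q$ tends to one when the bounds on the rank and on the field grow independently of each other.
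\end{abstract}

\maketitle

\section{Introduction}

Call a finite group \emph{regular} if it is the group of a Galois extension of $\Q(t)$ in which $\Q$ is algebraically closed. Such a group and all its quotients are Galois groups over every number field. With the realization of $M_{23}$ \cite{M23}, the inverse Galois problem for simple groups has become a problem on groups of Lie type. The smallest open cases, listed by Zywina \cite{ZywinaList}, are being settled one at a time; Shaska has realized $U_3(4)$ and $L_3(8)$ \cite{ShaskaU,ShaskaL}. General theorems are available over prime fields, for certain types or under congruence conditions \cite{MM}, and over arbitrary fields when the rank is about as large as the size of the field. In this paper we show, for all classical types in odd characteristic, that the rank need hardly grow with the field.

Let $p$ be an odd prime and $q=p^f$. By a \emph{classical group of dimension $n$ over $\F_q$} we mean one of
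\[
\SL_n(q),\qquad \SU_n(q),\qquad \Sp_n(q),\qquad \Omega_n^{\epsilon}(q),
\]
where both signs $\epsilon$ are allowed for even $n$. A prime $N\ne p$ is \emph{$a$-admissible} if the order of $p$ modulo $N$ is $ae$, where $e>1$ is squarefree and prime to $2p$. Let $\nu(q)$ be the least integer such that there are an $f$-admissible prime and a $2f$-admissible prime not exceeding it. For example, $\nu(p)\le11$ for every prime $p>5$ which is a primitive root modulo $7$ and has order five modulo $11$.

The main result, Theorem~\ref{thm:main}, says that there is an absolute constant $C$ such that \emph{every classical group of dimension $n\ge C\nu(q)^{10}$ over $\F_q$ is regular}. The number $\nu(q)$ behaves like a least quadratic nonresidue, and this has the following consequences (Corollaries~\ref{cor:dim} and~\ref{cor:count}).
\begin{itemize}
\item Fix $f$ and a large $n$. For all primes $p$ outside a set of upper density at most $\exp(-n^{1/11})$, all classical groups of dimension at least $n$ over $\F_{p^f}$ are regular.
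\item Fix $f$. For all but $O(x^{4/5})$ primes $p\le x$, the dimension $C(\log x)^{20}$ suffices.
\item Under the generalized Riemann hypothesis, a constant multiple of $(\log q)^{200}$ suffices for every odd $q$.
\item Among the simple groups of Lie type of rank at most $R$ over fields with at most $Y$ elements, the proportion of regular groups tends to one as $\min(R,Y)\to\infty$.
\end{itemize}
Only the third statement is conditional. We have not tried to optimize the exponents.

\subsection*{The idea}
The usual way to put $\F_q$ into a monodromy group is to use an inertia element with an eigenvalue which generates $\F_q$. If the eigenvalue has order $N$, rationality over $\Q$ forces $\varphi(N)$ conjugate branch points, and each of them adds to the dimension. For many $q$ every such $N$ is at least a power of $q$. We use instead a root of unity of small order $N$ which lies in an extension of $\F_q$, and generate $\F_q$ by its Gaussian periods. These are the character values of a representation $W$ of a metacyclic group $\Z/N\rtimes H$, which we realize on a cover of the line. We then tensor $W$ with the $p$-torsion of an elliptic curve $E$ over $\Q(x)$, twist by the square root of a variable polynomial $P(x)$, and take cohomology:
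\[
\text{small prime }N\ \to\ W\ \to\ W\otimes E[p]\otimes\sqrt{P}\ \to\ H^1\ \to\ \text{classical group over }\F_q .
\]
The type of the classical group is decided by the symmetry of $W$. Every large dimension is obtained by letting suitable singular fibers of $E$ coincide with branch points of $W$.

\subsection*{The outer automorphisms}
To obtain the quasisimple group itself, one has to remove a multiplier, a determinant and a spinor norm. The elliptic curve makes the weight even, so that the multiplier disappears after a Tate twist. The determinant is then a root of unity in the field of periods, hence a sign. The remaining characters are quadratic. We let $P$ vary over all polynomials of a given degree, and these characters are then square roots of products of independent linear forms in the coefficients of $P$. Adjoining them leaves the base rational (Lemma~\ref{lem:descent}), whatever the constants in front of the products may be. So these constants never have to be computed.

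\subsection*{Related work}
Classical groups over arbitrary finite fields were realized by V\"olklein \cite{Voelklein}, by Thompson and V\"olklein \cite{TV}, and by Dettweiler and Reiter \cite{DR00}, in dimensions which are large compared with $q$. The closest result is that of Dettweiler and Reiter \cite{DR23}, who realize $\SL_n(q)$ in odd characteristic for $n>8\varphi(q-1)+11$. They too make the determinant at most quadratic, by two middle convolutions. They ask about the groups of Lie type over a fixed field. Theorem~\ref{thm:main} applies to each odd $q$, but its point is the dependence on $q$. Nesterov \cite{Nesterov} obtains explicit series of linear and unitary groups over nonprime fields from cyclic covers of the line. Automorphic methods give some self-dual types in fixed rank, but not regularly, and either for a positive density of primes or without control of the exact field \cite{DW,KLS}.

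The family of quadratic twists is that of Katz \cite{KatzTwist}. Hall \cite{Hall} studied its monodromy modulo primes, and Zywina \cite{ZywinaO} used twists of elliptic curves to realize orthogonal groups over prime fields. Its restriction to a line is Katz's middle convolution \cite{KatzRLS}, and the operators of Proposition~\ref{prop:line} are a form of those in \cite{DR00}. Constructing finite fields from Gaussian periods of small conductor, under the Riemann hypothesis, is an idea of Adleman and Lenstra \cite{AL}. The classification of the finite simple groups enters through a theorem of Guralnick and Saxl \cite{GS}. No machine computation is used.

\subsection*{Organization}
Section~\ref{sec:prelim} contains the group theory. Section~\ref{sec:twists} treats the quadratic twists of an arbitrary sheaf, and Section~\ref{sec:sheaf} constructs the sheaf to be twisted. Section~\ref{sec:primes} bounds $\nu(q)$. The main theorem is proved in Section~\ref{sec:main}, and Section~\ref{sec:limits} says what it leaves open.

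\section{Preliminaries}\label{sec:prelim}

\subsection{The groups}
Let $G$ be a classical group of dimension $n>10$ over $\F_q$. We say that $G$ has type L, U, S or O according as it is linear, unitary, symplectic or orthogonal. Put $F=\F_{q^2}$ in type U and $F=\F_q$ otherwise, so that $G\le\GL_n(F)$. Let $\widehat G$ be the group of elements of determinant $\pm1$ in the general linear or unitary group in the types L and U, and the full isometry group in the types S and O. Then $\widehat G/G$ is elementary abelian, of order $2$, $2$, $1$, $4$ in the four types.

For $S\le\GL_n(\overline F)$ let $\Theta(S)$ be the group of pairs $(\varepsilon,i)\in\{\pm1\}\times\Z$ such that the natural module of $S$ is isomorphic to its twist by $x\mapsto x^{p^i}$, dualized if $\varepsilon=-1$. The standard description of the natural modules \cite[Chapter~2]{KL} gives
\begin{equation}\label{eq:theta}
\Theta(G)=\begin{cases}\langle(1,f)\rangle&\text{in type L},\\ \langle(-1,f)\rangle&\text{in type U},\\ \langle(1,f),(-1,0)\rangle&\text{in the types S and O}.\end{cases}
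\end{equation}

\begin{lemma}\label{lem:identify}
Let $S\le G$ be conjugate in $\GL_n(\overline F)$ to a classical group of dimension $n$ over some finite field of characteristic $p$. If $\Theta(S)\subset\Theta(G)$, then $S=G$.
\end{lemma}

\begin{proof}
The opposite inclusion is clear, so $\Theta(S)=\Theta(G)$. By \eqref{eq:theta}, $S$ is a classical group over $\F_q$, and it is linear, unitary or self-dual when $G$ is. In the first two cases $|S|=|G|$. In the third, the natural module of $S$ is absolutely irreducible, so it has a unique model over $F$, and its invariant bilinear form is unique up to a scalar. Hence $S$ is the classical group of the form which defines $G$.
\end{proof}

We use the following part of \cite[Theorem~7.1]{GS}.

\begin{theorem}[Guralnick--Saxl]\label{thm:GS}
Let $n>10$ and let $\Lambda\le\GL_n(\overline F)$ be finite, irreducible, primitive and tensor indecomposable. Suppose that a nonscalar element of $\Lambda$ has an eigenspace of codimension less than $\sqrt n/2$. Then $\Lambda$ has a normal subgroup which is either conjugate to a classical group of dimension $n$ in characteristic $p$, or an alternating group of degree $n+1$ or $n+2$ acting on its deleted permutation module.
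\end{theorem}

\subsection{Wall forms}\label{sec:wall}
Let $\beta$ be a nondegenerate symmetric or alternating form on an $F$-space $V$, and let $A$ be an isometry. The \emph{Wall form} of $A$ is the nondegenerate bilinear form on $(1-A)V$ defined by
\[
w_A\bigl((1-A)v,u\bigr)=\beta(v,u).
\]
Let $D(A)\in F^\times/F^{\times2}$ be its determinant. It is invariant under conjugation by isometries and multiplicative in orthogonal sums. If $\beta$ is alternating, then for $u=(1-A)v$ and $u'=(1-A)v'$ we have
\begin{equation}\label{eq:wall}
w_A(Au,u')=\beta(Av,v')-\beta(v,v')=w_A(u',u).
\end{equation}
If $\beta$ is symmetric, then $D$ is the spinor norm, and $(\det,D)$ identifies $\mathrm O(V)/\Omega(V)$ with $\{\pm1\}\times F^\times/F^{\times2}$ \cite[Chapter~11]{Taylor}. In even dimension $D(-1)$ is then the discriminant of $\beta$, which distinguishes the two types of form.

\section{The quadratic twists of a sheaf}\label{sec:twists}

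\subsection{The family}
Let $\Sigma$ be a Galois-stable set of $s$ points of the affine line over $\overline\Q$. Let $\cV$ be a lisse sheaf of $F$-spaces of rank $d$ on $\Pone_\Q\setminus\Sigma$ whose geometric monodromy is absolutely irreducible. Let $m\ge4$ be even. We regard polynomials of degree at most $m$ as binary forms of degree $m$, and let $X\subset\mathbb A^{m+1}_\Q$ be the open set of forms $P$ with $m$ distinct zeros, none of them in $\Sigma$. Its complement consists of the discriminant hypersurface, which is geometrically irreducible, and the hyperplanes $P(z)=0$ for $z\in\Sigma$.

Let $\cL_P$ be the sheaf of rank one attached to the double cover $y^2=P$. The sheaves $\cV\otimes\cL_P$ form a lisse sheaf on the complement, in $\Pone\times X$, of a divisor which is finite \'etale over $X$. Let $\pi$ be the projection of this complement to $X$, and let $\cF$ be the image of $R^1\pi_!$ in $R^1\pi_*$, twisted by $F(1)$. It is a lisse sheaf on $X$, with stalks
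\[
\cF_P=H^1\bigl(\Pone_{\overline\Q},\,j_*(\cV\otimes\cL_P)\bigr)(1),
\]
where $j$ is the inclusion of the open set on which the sheaf is lisse. A stalk is the space of classes of those cocycles $\delta$ of the fundamental group for which $\delta(\gamma)$ lies in the image of $\gamma-1$ for every loop $\gamma$ around a puncture. The geometric monodromy is induced by the action of braids on the fundamental group; see \cite{DWe} for these facts.

\subsection{The monodromy along a line}
Fix a monic separable $P_1\in\Q[x]$ of degree $m-1$ without zeros in $\Sigma$, and consider the line $P=(x-t)P_1$. Let $z_1,\dots,z_r$ be the zeros of $P_1$ and the points of $\Sigma$, with $z_1$ a zero of $P_1$. We take $x=\infty$ as base point. Since $P$ is monic, the fiber $V$ of $\cV\otimes\cL_P$ there does not depend on $t$. Choose standard loops $\gamma_0$ around $t$ and $\gamma_k$ around $z_k$, with $\gamma_0\gamma_1\cdots\gamma_r=1$. Then $\gamma_0$ acts on $V$ as $-1$. Let $A_k$ be the action of $\gamma_k$. It is $-1$ if $z_k$ is a zero of $P_1$, and a local monodromy of $\cV$ otherwise.

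Let $M$ be the stalk of $\cF$. Moving $t$ around $z_k$ gives the pure braid \cite[\S1.4]{Birman}
\begin{equation}\label{eq:braid}
\gamma_0\mapsto(\gamma_0\gamma_k)\gamma_0(\gamma_0\gamma_k)^{-1},\qquad
\gamma_k\mapsto\gamma_0\gamma_k\gamma_0^{-1},\qquad
\gamma_i\mapsto c\gamma_ic^{-1}\quad(0<i<k),
\end{equation}
which fixes $\gamma_i$ for $i>k$; here $c=\gamma_0\gamma_k\gamma_0^{-1}\gamma_k^{-1}$. Let $B_k$ be its action on $M$. Up to inversion, which will play no role, this is the local monodromy of $\cF$ at $t=z_k$. Put $\Lambda=\langle B_1,\dots,B_r\rangle$. For $z=z_k$ we also write $A_z$ and $B_z$.

\begin{proposition}\label{prop:line}
\begin{enumerate}
\item The group $\Lambda$ is absolutely irreducible on $M$, and
\[
n:=\dim M=(m-2)d+\sum_{z\in\Sigma}\rk(A_z-1).
\]
\item The action of $B_k$ on $(B_k-1)M$ is isomorphic to that of $-A_k$ on $(A_k-1)V$. In particular $\rk(B_k-1)\le d$ and $\det B_k=(-1)^{\rk(A_k-1)}\det A_k$. If $z_k$ is a zero of $P_1$, then $B_k\ne1$ and $(B_k-1)^2=0$.
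\item The scalar $-1$ is a product in which each $B_k$ occurs once, with exponent $\pm1$.
\item The local monodromy of $\cF$ around the discriminant hypersurface is unipotent.
\item If the $A_k$ preserve a nondegenerate alternating form $\omega$, then $\Lambda$ preserves a nondegenerate symmetric form for which $D(B_k)=D(A_k)$ for all $k$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $U_k=(A_k-1)V$ and $U=\bigoplus_{k=1}^rU_k$, with projections $\pi_k$. As $\gamma_0-1$ is invertible on $V$, every class has a unique cocycle with $\delta(\gamma_0)=0$. Writing $v_k=\delta(\gamma_k)$, we get
\[
M=\Bigl\{v\in U:\ \sum_kA_1\cdots A_{k-1}v_k=0\Bigr\}.
\]
For every $k$ there is an $i\ne k$ with $A_i=-1$. Hence $\dim M=\dim U-d$, which is the formula in (i), and $\pi_k(M)=U_k$.

We have $\delta(c)=-2v_k$. So the composite of $\delta$ with \eqref{eq:braid} takes the value $-2v_k$ on $\gamma_0$, the value $v_i+2(A_i-1)v_k$ on $\gamma_i$ for $0<i<k$, and the value $-v_k$ on $\gamma_k$. Subtracting the coboundary of $v_k$, we find
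\[
B_k=1+T\pi_k,\qquad (Tu)_i=(A_i-1)\Bigl(\sum_{k>i}u_k-\sum_{k<i}u_k\Bigr)-(A_i+1)u_i ,
\]
with $T$ an endomorphism of $U$. In particular $T(U_k)=(B_k-1)M$ and $T(U)\subset M$. Put $\sigma_i=\sum_{k>i}u_k-\sum_{k\le i}u_k$. Then $(Tu)_i=(A_i-1)\sigma_i-2u_i$ and $\sigma_{i-1}=\sigma_i+2u_i$. So an element of $\ker T$ is determined by $\sigma_r\in V$. Thus $\dim\ker T\le d$, and $T(U)=M$.

(i) Extend scalars to $\overline F$. Let $M'\ne0$ be an invariant subspace, and put $U'_k=\pi_k(M')$. From $T(U'_k)\subset M'$ we get $(A_i-1)U'_k\subset U'_i$ for all $i$ and $k$. Hence $\sum_kU'_k\subset V$ is a nonzero subspace stable under the $A_i$, and so it is $V$. Therefore $U'_i=U_i$ for all $i$, and $M'\supset T(U)=M$.

(ii) The map $T$ is injective on $U_k$, as one sees from a component $i\ne k$ with $A_i=-1$. For $u\in U_k$ we have $B_kTu=T(u+\pi_kTu)=T(-A_ku)$. The remaining assertions follow.

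(iii) We have $P=-t\,(1-x/t)P_1$, and the forms $(1-x/t)P_1$ stay in $X$ at $t=\infty$. So the monodromy at $t=\infty$ is that of $\sqrt{-t}$, namely $-1$.

(iv) A loop around the discriminant is given by the braid $\gamma_0\mapsto\gamma_0\gamma_1\gamma_0^{-1}$, $\gamma_1\mapsto\gamma_0$. On the space of all cocycles it replaces the values $(v_0,v_1)$ on $\gamma_0,\gamma_1$ by $(2v_0-v_1,v_0)$ and fixes the other values. This map is unipotent.

(v) Let $w_k$ be the Wall form of $A_k$, and define a form on $U$ by
\[
\beta(u,u')=-\sum_kw_k\bigl((Tu)_k,u'_k\bigr).
\]
For $u\in U_i$ and $u'\in U_k$ with $i<k$, both $\beta(u,u')$ and $\beta(u',u)$ equal $-\omega(u,u')$. For $u,u'\in U_k$ we get $\beta(u,u')=w_k(u,u')+w_k(u',u)$ by \eqref{eq:wall}. So $\beta$ is symmetric, and its radical is $\ker T$. It therefore induces, through $T$, a nondegenerate form on $M$, which we also call $\beta$. It satisfies
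\[
\beta(v,Tu')=-w_k(\pi_kv,u')\qquad(v\in M,\ u'\in U_k).
\]
With $u=\pi_kv$ and $u'=\pi_kv'$ this gives
\[
\beta(B_kv,B_kv')-\beta(v,v')=-w_k(u,u')-w_k(u',u)+\beta(Tu,Tu')=0 .
\]
Finally $(1-B_k)v=T(-\pi_kv)$, so the same formula shows that $T$ carries $w_k$ to the Wall form of $B_k$.
\end{proof}

\begin{proposition}\label{prop:big}
If $n>\max(10,4d^2,2ds)$, then $\Lambda$ has a normal subgroup which is conjugate in $\GL_n(\overline F)$ to a classical group of dimension $n$ in characteristic $p$.
\end{proposition}

\begin{proof}
We work over $\overline F$ and check the hypotheses of Theorem~\ref{thm:GS}. Suppose that $\Lambda$ permutes at least two direct summands of $M$ transitively. If $z_k$ is a zero of $P_1$, then $B_k$ has order $p\ge3$ and $(B_k-1)^2=0$, so it moves no summand. For $z\in\Sigma$, the summands moved by $B_z$ have total dimension at most $2\rk(B_z-1)\le2d$. Every summand is moved by some generator, so $n\le2ds$, a contradiction.

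Suppose that $\Lambda$ preserves a decomposition $M=M_1\otimes M_2$ with $1<\dim M_1\le\dim M_2$. If $g_1$ is not scalar, then every eigenspace of $g_1\otimes g_2$ has codimension at least $\dim M_2$; to see this, restrict $g_1$ to an invariant plane on which it is not scalar. Since $\dim M_2\ge\sqrt n>d$, all $B_k$ are scalar on $M_1$. This contradicts irreducibility.

The element $B_1$ is not scalar and has an eigenspace of codimension $d<\sqrt n/2$. It remains to exclude the alternating case. There $B_1$ would be a permutation of order $p$. It moves at most $\frac32(d+2)$ letters, so it has two fixed letters. If $l$ is one of them, the vectors $e_i-e_l$, with $i$ in a $p$-cycle of $B_1$, span a Jordan block of size $p$ in the deleted permutation module. This contradicts $(B_1-1)^2=0$.
\end{proof}

\subsection{Removing the quadratic characters}

\begin{lemma}\label{lem:descent}
Suppose that $m+1\ge s$, that the image of $\pi_1(X)$ in $\GL(M)$ lies in $\widehat G$, and that $\Lambda\supset G$. Suppose also that there are rational points $z\in\Sigma$ whose elements $B_z$ form a basis of $\widehat G/G$. Then $G$ is regular.
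\end{lemma}

\begin{proof}
Let $b_1,\dots,b_j$ be these points, so $j\le2$. The dual basis gives quadratic characters of $\pi_1(X)$, which we represent by squarefree polynomials $\Delta_1,\dots,\Delta_j$ over $\Q$ in the coefficients of $P$. The characters are unramified along the discriminant by Proposition~\ref{prop:line}(iv). Hence the $\Delta_i$ vanish only on the hyperplanes $P(z)=0$ with $z\in\Sigma$. Our line meets such a hyperplane transversally at $t=z$, away from the rest of the boundary. So $P(b_l)$ divides $\Delta_i$ exactly when $l=i$.

Let $\Phi\in\Q[x]$ be the separable polynomial whose zeros are the other points of $\Sigma$. Then $\Delta_i=P(b_i)\Delta'_i$, where $\Delta'_i$ is a polynomial in the coefficients of $P\bmod\Phi$. Since $m+1\ge s$, these coefficients and the $P(b_i)$ are part of a system of linear coordinates on $\mathbb A^{m+1}_\Q$. The equations $y_i^2=\Delta_i$ can be solved for $P(b_i)$, so the field $\Q(X)(y_1,\dots,y_j)$ is purely transcendental over $\Q$. Over this field the arithmetic and the geometric monodromy groups of $\cF$ are both equal to $G$. Thus $G$ has a regular realization over a rational function field in $m+1$ variables. By Bertini's theorem, its restriction to a general line defined over $\Q$ is a regular realization over $\Q(t)$.
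\end{proof}

\section{The sheaf attached to a classical group}\label{sec:sheaf}

All implied constants in this section are absolute.

\subsection{A metacyclic group}
For $i=1,2$ let $N_i\le\nu(q)$ be an $if$-admissible prime, and let $ife_i$ be the order of $p$ modulo $N_i$. Then $q$ has order $e_1$ modulo $N_1$ and order $2e_2$ modulo $N_2$, and $q^{e_2}\equiv-1\pmod{N_2}$. According to the type of $G$, define an odd integer $N$ and a cyclic subgroup $H$ of $(\Z/N)^\times$, of order $h$:
\begin{center}
\begin{tabular}{@{}llll@{}}
\toprule
type & $N$ & $H$ & $h$\\
\midrule
L & $N_1N_2$ & $\langle q\rangle$ & $\operatorname{lcm}(e_1,2e_2)$\\
U & $N_2$ & $\langle q^2\rangle$ & $e_2$\\
S, and O with $q\equiv1\pmod4$ & $N_2$ & $\langle q\rangle$ & $2e_2$\\
O with $q\equiv3\pmod4$ & $N_1$ & $\langle-q\rangle$ & $2e_1$\\
\bottomrule
\end{tabular}
\end{center}
In each case $h$ is squarefree and prime to $p$, and $3\le h<N\le\nu(q)^2$. Let $\Gamma=\Z/N\rtimes H$, and let $W$ be the representation of dimension $h$ induced from a faithful character $\Z/N\to\overline F^\times$. It is irreducible, because $H$ permutes the faithful characters freely. A generator of $\Z/N$ has the eigenvalues $\zeta^u$, $u\in H$, for some primitive $N$-th root of unity $\zeta$. An element of prime order $\ell$ with nontrivial image in $H$ permutes the eigenlines freely, so its fixed space has dimension $h/\ell$. Since $|F|\in H$, the character of $W$ has values in $F$, and we regard $W$ as a representation over $F$.

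\begin{lemma}\label{lem:W}
\begin{enumerate}
\item If $\varepsilon p^i\in H$ with $\varepsilon=\pm1$, then $(\varepsilon,i)\in\Theta(G)$.
\item In type \textup{U}, the twist of $W$ by $x\mapsto x^q$ is the dual of $W$.
\item In the types \textup{S} and \textup{O}, $W$ has a nondegenerate invariant symmetric form. In type \textup{O} its discriminant is not a square.
\item In the types \textup{L} and \textup{U}, the subfield $K$ of $\Q(\zeta_N)$ fixed by $H$ contains no roots of unity other than $\pm1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) In the first three rows we have $p^i\in\langle q\rangle$ modulo $N_2$, and so $i=fj$. In type L it follows that $\varepsilon\in\langle q\rangle$ modulo $N_1$; this group has odd order, so $\varepsilon=1$. In type U we have $\varepsilon q^j\in\langle q^2\rangle$, and $\varepsilon=(-1)^j$ because $e_2$ is odd. In the last row $f$ is odd, so $p$ has odd order modulo $N_1$; hence $p^i\in\langle q\rangle$ and $f\mid i$. Now compare with \eqref{eq:theta}.

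(ii) We have $-q=q^{e_2+1}\in H$.

(iii) If $N=N_2$, take $W=\F_{q^h}$, with $\Z/N$ acting by powers of $\zeta$ and $q\in H$ by the Frobenius map. The form $\Tr(x\,y^{q^{e_2}})$ is symmetric and invariant. Let $F'=\F_{q^{e_2}}$, and let $\alpha$ be a nonsquare in $F'$. Then $W=F'\perp\sqrt\alpha\,F'$, so the discriminant is the class of $N_{F'/F}(-\alpha)=-N_{F'/F}(\alpha)$. This is a nonsquare if $q\equiv1\pmod4$.

If $N=N_1$, take $W=\F_{q^{e_1}}^{\,2}$. Here $\Z/N$ acts by $(\zeta,\zeta^{-1})$, the element $q$ by the Frobenius map, and $-1\in H$ by exchanging the coordinates. The quadratic form $\Tr(xy)$ is invariant and hyperbolic. Its discriminant is $(-1)^{e_1}=-1$, a nonsquare since $q\equiv3\pmod4$.

(iv) The integer $N$ is squarefree, and $H$ is nontrivial modulo each of its prime factors.
\end{proof}

\begin{lemma}\label{lem:cover}
There is a regular Galois extension of $\Q(x)$ with group $\Gamma$, unramified at $\infty$, with $O(h^3N)$ branch points, among which are:
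\begin{enumerate}
\item a point with inertia group $\Z/N$;
\item for each odd prime $\ell\mid h$, $\ell-1$ closed points of degree $\ell-1$, whose inertia groups have order $\ell$ and inject into $H$;
\item if $h$ is even, six rational points $b_1,\dots,b_6$ with inertia groups of order two.
\end{enumerate}
\end{lemma}

\begin{proof}
For $k\ge3$ there is a regular cyclic extension of $\Q(x)$ of degree $k$ which is totally ramified at the primitive $k$-th roots of unity and unramified elsewhere \cite[\S4.2]{SerreTopics}. For an odd prime $\ell\mid h$, add the characters of $\ell-1$ rational translates of the extension of degree $\ell$, with disjoint branch loci. If $h$ is even, take also the character of $\sqrt{(x-b_1)\cdots(x-b_6)}$ for distinct rational $b_i$. Together these characters give a regular $H$-cover $\mathcal C\to\Pone$ with $O(h^2)$ branch points. Its genus $g$ is $O(h^3)$.

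Some multiple of the fiber over $\infty$ has degree between $2g+1$ and $2g+h$, and it is very ample. A general element $y$ of its Riemann--Roch space over $\Q$ has degree $O(h^3)$ and is fixed by no element $u\ne1$ of $H$. The functions $y\circ u-y$ are then nonconstant, because $u$ has finite order. Consider the points of $\mathcal C$ at which $y-\xi$ is a primitive $N$-th root of unity. For all but finitely many $\xi\in\Q$, the function $y$ is unramified at these points, no two of them are in the same $H$-orbit, and none lies over $\infty$ or over a branch point of $\mathcal C$.

Pull back the cyclic extension of degree $N$ along $y-\xi$. This gives a character of the absolute Galois group of $\Q(\mathcal C)$, and by induction a homomorphism from that of $\Q(x)$ to $(\Z/N)[H]\rtimes H$. Compose it with the map to $\Gamma$ given by the inclusion $H\subset\Z/N$. At each of the $O(h^3N)$ new branch points, inertia is generated by a unit multiple of one basis element of $(\Z/N)[H]$, so its image is $\Z/N$. In particular the geometric monodromy is all of $\Gamma$. The character is unramified over the branch points of $\mathcal C$, so the inertia groups there inject into $H$.
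\end{proof}

\subsection{The elliptic curve}
Lemma~\ref{lem:cover} turns $W$ into a sheaf. Twist it by a quadratic character which is ramified exactly at four new rational points $b'_1,\dots,b'_4$ and, if $h$ is even, at $b_2$ and $b_4$. In type S, tensor further with the symplectic representation $Q_8\subset\SL_2(\F_p)$ of the quaternion group. For this we use a fixed regular realization of $Q_8$ \cite[Chapter~IV]{MM}, moved so that its branch points are new and different from $\infty$.

Call the resulting sheaf $\cA$. Its rank is $w=\kappa h$, where $\kappa=2$ in type S and $\kappa=1$ otherwise. Its geometric monodromy is absolutely irreducible, and its arithmetic monodromy group has order prime to $p$. Let $\Sigma_0$ be the set of its branch points, $g_z$ the local monodromy at $z$, and $c_z=\rk(g_z-1)$. All $c_z$ are divisible by $\kappa$.

Let $Z$ be a finite Galois-stable subset of the affine line, consisting of a rational point $b_0\notin\Sigma_0$ and of some points of $\Sigma_0$. Let $R\in\Q[x]$ be the monic separable polynomial with zero set $Z$. Choose $R'\in\Q[x]$ such that $R'$ and $R-R'$ are separable of degree $|Z|$ and have no zero in $\Sigma_0\cup Z$. Put $\lambda=R/R'$, and consider the Legendre curve
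\[
E\colon\ \eta^2=\xi(\xi-1)(\xi-\lambda)
\]
over $\Q(x)$. Let $\cE$ be the sheaf $H^1(E,\F_p)$, which has an alternating pairing with values in $\F_p(-1)$. The map $\lambda$ is unramified over $0$, $1$, $\infty$. So $\pi_1$ of the complement of these three fibers maps geometrically onto that of $\Pone\setminus\{0,1,\infty\}$, and the geometric monodromy group of $\cE$ is $\SL_2(\F_p)$. The local monodromy is conjugate in this group to a fixed transvection $u$ at the points with $\lambda=0$ or $1$, and to $-u$ at the poles of $\lambda$. Put
\[
\cV=\cA\otimes\cE,\qquad \Sigma=\Sigma_0\cup\lambda^{-1}\{0,1,\infty\},\qquad d=2w .
\]
The kernel of the geometric monodromy of $\cA$ contains the inertia group at $b_0$. Its image under $\cE$ is thus a normal subgroup containing a transvection, hence all of $\SL_2(\F_p)$. So $\cV$ is geometrically absolutely irreducible, and Section~\ref{sec:twists} applies to it.

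\begin{proposition}\label{prop:rank}
Let $n\ge C\nu(q)^{10}$, with $C$ a large absolute constant, and let $n$ be even in type \textup{S}. Then $Z$ and an even $m\ge\max(4,s)$ can be chosen such that $\cF$ has rank $n$ and $n>\max(10,4d^2,2ds)$. The set $Z$ contains no point with inertia group $\Z/N$. If $h$ is even, it contains $b_1$, $b_2$, $b_3$ but not $b_4$, and the same properties of $m$ and $n$ hold after replacing $b_3$ by $b_4$.
\end{proposition}

\begin{proof}
At a point of $Z$ we have $A_z=g_z\otimes u$, and $\rk(A_z-1)=w+c_z$, with $c_{b_0}=0$. At a point of $\Sigma_0\setminus Z$ the rank is $2c_z$. It is $w$ where $\lambda=1$, and $2w$ at the poles of $\lambda$. By Proposition~\ref{prop:line}(i), the rank of $\cF$ is
\begin{equation}\label{eq:rank}
2w(m-2)+4w|Z|+2\sum_{z\in\Sigma_0}c_z-\sum_{z\in Z}c_z .
\end{equation}
For even $m$ the first two terms are divisible by $4w$. We first choose $Z$ so that \eqref{eq:rank} is congruent to $n$ modulo $4w$.

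Start with $b_0$ and, if $h$ is even, with $b_1,b_2,b_3$. For each prime $\ell\mid h$ we may add up to $\ell-1$ closed points of degree $\ell-1$ with inertia of order $\ell$; for $\ell=2$ we use $b_5$. Each of them contributes $\kappa(\ell-1)^2h/\ell$ to the last sum. Since $h$ is squarefree, $(\ell-1)^2h/\ell$ is a unit modulo $\ell$ and zero modulo the other prime factors of $h$. So these contributions represent every multiple of $\kappa$ modulo $\kappa h=w$. Adding up to three of the points $b'_i$, each with $c_z=w$, we reach every multiple of $\kappa$ modulo $4w$. As $n$ and all $c_z$ are divisible by $\kappa$, the congruence can be met.

There is now an even integer $m$ for which \eqref{eq:rank} equals $n$. We have $|Z|=O(h^2)$, so $s=O(h^3N)=O(\nu(q)^8)$, while $d\le4\nu(q)^2$. Moreover $n\le(m+s)d$. The inequalities follow if $C$ is large. The last assertion holds because $c_{b_3}=c_{b_4}=w/2$.
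\end{proof}

\subsection{The arithmetic monodromy}

\begin{proposition}\label{prop:arith}
In a suitable basis, the image of $\pi_1(X)$ in $\GL(M)$ lies in $\widehat G$. In type \textup{O} with $n$ even, this is asserted for one of the two signs $\epsilon$.
\end{proposition}

\begin{proof}
By Poincar\'e duality, the sheaf $\cF$ attached to $\cA^\vee\otimes\cE$ is the dual of the one attached to $\cA\otimes\cE$. Indeed, the pairing on $\cE$ and the cup product each contribute a twist by $-1$, and these are cancelled by the twists in the definition of $\cF$. Both pairings reverse the symmetry of a form. By Lemma~\ref{lem:W}, $\cF$ therefore has an invariant nondegenerate form with values in $F$, which is symmetric in type O, alternating in type S and sesquilinear in type U. In the last case it is a multiple of a Hermitian form, by absolute irreducibility.

It remains to prove that $\det\cF$ takes the values $\pm1$ in the types L and U. By Hilbert's irreducibility theorem it suffices to do this for the Galois representation $\cF_P$ at each $P\in X(\Q)$. Put $\cG=\cV\otimes\cL_P$, and let $\mathcal O$ be the ring of Witt vectors of $F$. The monodromy group of $\cA$ has order prime to $p$, so $\cA$ lifts to $\mathcal O$, with character values in the field $K$ of Lemma~\ref{lem:W}(iv). With $H^1(E,\Z_p)$ this gives a lift $\widetilde\cG$ of $\cG$. Each local monodromy is the product of commuting elements, one of order prime to $p$ and the other equal to $1$ or to $1\otimes\left(\begin{smallmatrix}1&2\\0&1\end{smallmatrix}\right)$ in a suitable basis. So the invariants of inertia have the same rank on $\widetilde\cG$ and on $\cG$, and $j_*$ commutes with reduction. Since $H^0$ and $H^2$ of $j_*\cG$ vanish, the module
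\[
\widetilde\cF_P=H^1(\Pone_{\overline\Q},j_*\widetilde\cG)(1)
\]
is free over $\mathcal O$, with reduction $\cF_P$.

After inverting $p$ and undoing the Tate twist, it is a subquotient of the compactly supported cohomology of a smooth surface, with scalars extended: one takes $E$ over a finite cover which trivializes $\cA\otimes\cL_P$. It is therefore Hodge--Tate \cite{Faltings}. A Hodge--Tate character of the Galois group of $\Q$ is a power of the cyclotomic character times a character of finite order \cite[Chapter~III]{SerreAb}. By \cite[Th\'eor\`eme~3.2.3]{Deligne}, $\widetilde\cF_P$ is pure of weight zero. So its determinant has finite order.

At almost all primes $\ell$, the characteristic polynomial of Frobenius on $\widetilde\cF_P(-1)$ is the $L$-function of $E$ over $\F_\ell(x)$, twisted by the Artin representation which lifts $\cA\otimes\cL_P$. Its Euler factors have coefficients in $K$. Thus the values of $\det\widetilde\cF_P$ are roots of unity in $K$, and they are $\pm1$ by Lemma~\ref{lem:W}(iv).
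\end{proof}

\section{The auxiliary primes}\label{sec:primes}

\begin{proposition}\label{prop:nu}
\begin{enumerate}
\item For every odd prime power $q$ one has $\nu(q)\le q^{10}$.
\item If the Riemann hypothesis holds for Dedekind zeta functions, then $\nu(q)\ll(\log q)^{20}$, with an absolute constant.
\item For fixed $f$ and large $y$, the primes $p$ with $\nu(p^f)>y$ have upper density at most $\exp(-y/\log^2y)$.
\item For fixed $f$, the number of primes $p\le x$ with $\nu(p^f)>(\log x)^2$ is $O(x^{4/5})$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $a=f$ or $2f$.

(i) Choose $e\in\{3,5\}$ different from $p$. By Zsigmondy's theorem there is a prime modulo which $p$ has order $ae$.

(ii) Put $b=24a$ and $L=\Q(\zeta,p^{1/b^2})$, where $\zeta$ is a root of unity of order $b^2$. Then $[L:\Q]\le b^4$, and the largest abelian subfield of $L$ is $\Q(\zeta,\sqrt p)$. There is an automorphism $\sigma$ of $L$ with
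\[
\sigma(\zeta)=\zeta^{1+b},\qquad \sigma(p^{1/b^2})=\zeta^{24}p^{1/b^2}.
\]
Indeed, the Kummer extension $L/\Q(\zeta)$ has degree $b^2$ unless $p\mid b$. If $p\mid b$, it has degree $b^2/2$, and the only constraint is that $\sigma$ fix $\sqrt p\in\Q(\zeta^b)$, which it does.

Let $N\nmid pb$ be a prime whose Frobenius is conjugate to $\sigma$. Then $k=(N-1)/b$ is prime to $b$, and $p^k$ has order $a$ modulo $N$. So $p$ has order $ae$ with $e\mid k$. Hence $N$ is $a$-admissible unless one of the following holds:
\begin{itemize}
\item $\ell^2\mid N-1$ for some prime $\ell\nmid pb$;
\item $p\nmid b$ and $p\mid N-1$;
\item $N\mid p^a-1$.
\end{itemize}
Among our primes $N$, the first condition has relative density $1/\ell(\ell-1)$, and these numbers have sum less than $1/4$ because $\ell\ge5$. The second has relative density at most $2/(p-1)\le1/2$. The third excludes $O(a\log p)$ primes.

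Let $c$ be the size of the conjugacy class of $\sigma$. We apply the conditional Chebotarev theorem \cite[Th\'eor\`eme~4]{SerreCheb} to $L$, to $L(\zeta_p)$, and to $L(\zeta_{\ell^2})$ for $\ell\le x^{1/4}$. Each application has the error $O(c\sqrt x\log(pbx))$. For larger $\ell$ we use the trivial bound $x/\ell^2$. The number of $a$-admissible primes up to $x$ is then at least
\[
\frac{c}{4b^4}\operatorname{li}(x)-O\bigl(c\,x^{3/4}\log(pbx)+a\log p\bigr).
\]
This is positive when $x$ is a large constant multiple of $(b^4\log p)^5$. Finally $b^4\log p\ll(\log q)^4$.

(iii) Let $\mathcal N$ be the set of primes $N\le y$ of the form $2ae+1$, with $e>1$ odd and squarefree. Among the primes $N\equiv1+2a\pmod{4a}$, those with $\ell^2\mid e$ have relative density at most $1/\ell(\ell-1)$. The sum of these numbers over the odd primes $\ell$ is less than $1/2$. Use the Siegel--Walfisz theorem for $\ell\le\log^2y$, and the trivial bound for larger $\ell$. This gives $|\mathcal N|\gg_a y/\log y$.

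For $N\in\mathcal N$ there are $\varphi(ae)\gg N/\log\log y$ residue classes of order $ae$. If a prime $p>y$ lies in one of them, then $N$ is $a$-admissible. By Dirichlet's theorem, the primes which avoid all these classes have density
\[
\prod_{N\in\mathcal N}\Bigl(1-\frac{\varphi(ae)}{N-1}\Bigr)\le\exp\Bigl(-\frac{c_a\,y}{\log y\,\log\log y}\Bigr)
\]
for some $c_a>0$. This proves (iii).

(iv) Take $y=(\log x)^2$ and $j=\lfloor\log x/(2\log y)\rfloor$, so that $j\le\sqrt y$. A product of $j$ primes of $\mathcal N$ is at most $\sqrt x$. By the large sieve \cite[Theorem~7.14]{IK}, the number of integers up to $x$ which avoid the above classes is $O(x/J)$, where
\[
J\ \ge\ \binom{|\mathcal N|}{j}\Bigl(\frac{c}{\log\log y}\Bigr)^j\ \ge\ y^{(1/2-o(1))j}\ =\ x^{1/4-o(1)}
\]
with a constant $c>0$. The primes $p\le y$ are negligible.
\end{proof}

\section{The main theorem}\label{sec:main}

\begin{theorem}\label{thm:main}
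There is an absolute constant $C$ with the following property. Let $q$ be an odd prime power and $n\ge C\nu(q)^{10}$. Then every classical group of dimension $n$ over $\F_q$ is the Galois group of a regular extension of $\Q(t)$. In particular this group and its simple quotient are Galois groups over every number field.
\end{theorem}

\begin{proof}
Take the sheaf $\cV$ for the type in question, with $Z$ and $m$ as in Proposition~\ref{prop:rank}. Let $G$ be the classical group of this type given by Proposition~\ref{prop:arith}. In type O with $n$ even, the sign of $G$ is not yet known; it is treated in the last step.

\emph{The group $\Lambda$ contains $G$.} Let $S$ be the normal classical subgroup of $\Lambda$ given by Proposition~\ref{prop:big}. It is perfect and lies in $\widehat G$, so $S\le G$. Let $(\varepsilon,i)\in\Theta(S)$. Since $S$ is absolutely irreducible and normal, the corresponding twist of the $\Lambda$-module $M$ is isomorphic to $M\otimes\chi$ for a character $\chi$ of $\Lambda$.

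Let $z$ be a point with inertia group $\Z/N$ in Lemma~\ref{lem:cover}. By Proposition~\ref{prop:line}(ii), the element $B_z$ has the eigenvalue $1$ with multiplicity $n-d>n/2$, and its other eigenvalues are the $-\zeta^{v}$ with $v\in H$. Hence $\chi(B_z)=1$, and then $\varepsilon p^iH=H$. By Lemma~\ref{lem:W}(i) we have $(\varepsilon,i)\in\Theta(G)$, and Lemma~\ref{lem:identify} gives $S=G$.

\emph{A basis of $\widehat G/G$.} In type S there is nothing to prove. At a point of $Z$ we have $\det A_z=1$, so $\det B_z=(-1)^{w+c_z}$. In type U the number $w=h$ is odd, so $\det B_{b_0}=-1$. In the types L and O we have $h\equiv2\pmod4$ and $c_{b_1}=c_{b_2}=h/2$, so $\det B_{b_1}=\det B_{b_2}=-1$. This settles the types L and U.

In type O, the form of Proposition~\ref{prop:line}(v) is proportional to the one which defines $G$, by absolute irreducibility. The involutions of $\Gamma$ are all conjugate. Let $g$ be one of them, with eigenspaces $W^+$ and $W^-$, both of dimension $h/2$. The local monodromy of $\cA$ is conjugate to $g$ at $b_1$ and $b_3$, and to $-g$ at $b_2$ and $b_4$. Decompose $W\otimes\F_p^2$ according to $W=W^+\perp W^-$. The Wall form of $1\otimes u'$ on $W^\pm\otimes\F_p^2$ is the tensor product of the form on $W^\pm$ with $w_{u'}$. As $1-u$ has rank one and $1+u$ has rank two, we get
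\begin{equation}\label{eq:spinor}
D(\pm g\otimes u)=\disc(W^\pm)\,\bigl(D(u)D(-u)\bigr)^{h/2},\qquad D(g\otimes1)=D(-g\otimes1).
\end{equation}
By Proposition~\ref{prop:line}(v), the ratio of the spinor norms of $B_{b_1}$ and $B_{b_2}$ is therefore $\disc W$. This is a nonsquare by Lemma~\ref{lem:W}(iii). So $B_{b_1}$ and $B_{b_2}$ form a basis of $\widehat G/G$.

In all types, Lemma~\ref{lem:descent} now shows that $G$ is regular.

\emph{The two signs.} Let $G$ be of type O with $n$ even. By Proposition~\ref{prop:line}(iii) and (v), the discriminant of the form on $M$ is
\[
D(-1)=\prod_kD(A_k).
\]
Repeat the construction with $b_4$ in place of $b_3$ in $Z$. The rank and the preceding steps are unchanged. In the list of the conjugacy classes of the $A_k$, the pair $g\otimes u$, $-g\otimes1$ is replaced by the pair $g\otimes1$, $-g\otimes u$, and nothing else changes. By \eqref{eq:spinor} the discriminant is multiplied by $\disc W$. So the two constructions realize $\Omega_n^+(q)$ and $\Omega_n^-(q)$.
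\end{proof}

\begin{corollary}\label{cor:dim}
\begin{enumerate}
\item Fix $f$, and let $n$ be large in terms of $f$. The primes $p$ for which some classical group of dimension at least $n$ over $\F_{p^f}$ is not regular have upper density at most $\exp(-n^{1/11})$.
\item Fix $f$. For all but $O(x^{4/5})$ primes $p\le x$, every classical group of dimension at least $C(\log x)^{20}$ over $\F_{p^f}$ is regular.
\item Assume the Riemann hypothesis for Dedekind zeta functions. There is an absolute constant $C'$ such that, for every odd $q$, every classical group of dimension at least $C'(\log q)^{200}$ over $\F_q$ is regular.
\end{enumerate}
\end{corollary}

\begin{proof}
Combine Theorem~\ref{thm:main} with Proposition~\ref{prop:nu}, taking $y=(n/C)^{1/10}$ in (i).
\end{proof}

\begin{corollary}\label{cor:count}
Among the finite simple groups of Lie type of rank at most $R$ over fields with at most $Y$ elements, the proportion of regular groups tends to one as $\min(R,Y)\to\infty$.
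\end{corollary}

\begin{proof}
Fix a large $n$. The exceptional groups and the classical groups of dimension less than $n$ make up a proportion $O(n/R)$. The fields which are not of odd prime order make up a proportion which tends to zero with $1/Y$. By Corollary~\ref{cor:dim}(i) with $f=1$, the upper limit of the proportion of nonregular groups is $O(\exp(-n^{1/11}))$. Now let $n\to\infty$.
\end{proof}

\section{What remains open}\label{sec:limits}

The construction uses quadratic twists, and it gives nothing for even $q$. Nor does it give a bound for the dimension which is independent of $q$. One has $\nu(q)>6f$, and $\nu(p)>y$ whenever $p\equiv1$ modulo all primes up to $y$. So the families $\operatorname{PSL}_2(q)$ and $U_3(q)$, and the groups which remain on the list of \cite{ZywinaList}, are not reached. The Riemann hypothesis is used only to produce two small admissible primes for each $q$. Any unconditional bound for $\nu(q)$ by a power of $\log q$ would make Corollary~\ref{cor:dim}(iii) unconditional, with another exponent.

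\end{document}
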